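\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\QD}{\mathrm{QD}_{1,0}}
\newcommand{\Wd}{\mathrm{Weld}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\BCLE}{\mathrm{BCLE}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\s}[1]{\mathsf{#1}}
\newcommand{\h}[1]{\widehat{\mathsf{#1}}}

\begin{document}
\title{Annulus crossing formulae for critical Ising and Potts spin clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the scaling limits of two crossing probabilities for the critical Ising model on a doubly connected domain with free boundary conditions. The first is the probability that a path of plus spins joins the two boundaries. The second is the probability that paths of both signs do so; its limit is the eta quotient predicted by Dubail, Jacobsen and Saleur. Both limits depend only on the conformal modulus. We obtain the analogous formulae for all percolations of non-simple conformal loop ensembles (CLE), and for the three-state Potts model under the assumption that its random-cluster loops converge to CLE. Following Sun, Xu and Zhuang, we read the crossing probabilities from the random moduli of Liouville quantum gravity (LQG) annuli. Since spin models are not local, these annuli have to be cut out by the model itself. A monotone ratio of partition functions, whose limit is computed by the same method, then transfers the formulae from random annuli to deterministic ones.
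\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Whether a cluster of equal spins connects two parts of the boundary is one of the simplest geometric questions about a spin model. For the critical planar Ising model with free boundary conditions, Langlands, Lewis and Saint-Aubin~\cite{LLS} gave numerical evidence that such crossing probabilities have conformally invariant limits. Benoist, Duminil-Copin and Hongler~\cite{BDH} proved this in simply connected domains. For the annulus, Dubail, Jacobsen and Saleur~\cite{DJS} used a Coulomb gas analysis of the dilute $O(n)$ model to predict the exact probability that a spin interface joins the two boundaries. To our knowledge this prediction has remained open, as has the existence of the limit.

In this paper we prove the prediction in every annulus bounded by two Jordan curves. We also compute the probability of a crossing by one prescribed spin, and the counterparts of both formulae for Potts spin clusters. We know of no earlier prediction for these.

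The closest earlier results are the following. Sun, Xu and Zhuang~\cite{SXZ} found annulus crossing formulae for Bernoulli percolation. They remark that their approach should extend to spin models, but give no formula or argument for them. Ang, Remy and Sun~\cite{ARS} computed annulus partition functions of simple CLE, which correspond to constant boundary spins; see~\cite{JSW} for another derivation. For Potts spin clusters, the arm exponents were found in~\cite{KL,LSYZ}, and the two-point connectivity in the disk was recently derived in~\cite{CJSW}. See also~\cite{MW} for a martingale approach to exact formulae for CLE.

\subsection{Main results}

Let $\Omega$ be a bounded Jordan domain, and let $H\subset\Omega$ be the closure of a Jordan domain containing $0$. Let $\tau=\Mod(\Omega\setminus H)$, so that $\Omega\setminus H$ is conformally equivalent to $\{e^{-2\pi\tau}<|z|<1\}$, and put $q=e^{-\pi/\tau}$. Let $\Omega_\delta\subset\delta\Z^2$ be the graph enclosed by a simple lattice polygon which converges uniformly, as a curve, to $\partial\Omega$. Let $K_\delta$ be the connected component of $0$ in $H\cap\delta\Z^2$.

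The critical $Q$-state Potts model on $\Omega_\delta\setminus K_\delta$ with free boundary conditions gives a spin configuration a weight $1+\sqrt Q$ for each edge whose endpoints agree. We call a vertex \emph{red} if its spin is $1$ and \emph{blue} otherwise. For $Q=2$ this is the Ising model, and the two colours are plus and minus. A \emph{crossing} is a nearest-neighbour path from $\partial\Omega_\delta$ to a neighbour of $K_\delta$. Let $p_R^\delta$ be the probability that a red crossing exists. Let $p_{RB}^\delta$ be the probability that a red crossing and a blue crossing both exist.

\begin{theorem}\label{thm:ising}
For the critical Ising model,
\begin{align}
\lim_{\delta\to0}p_R^\delta&=\frac{\sum_{k\in\Z}(-1)^k\big(q^{(8k+1)^2/48}-q^{(8k+3)^2/48}\big)}{q^{1/48}\prod_{n\ge1}(1-q^n)(1+q^{n-1/2})},\label{eq:i1}\\
\lim_{\delta\to0}p_{RB}^\delta&=\sqrt6\,\frac{\eta(i\tau)\,\eta(12i\tau)^2}{\eta(6i\tau)\,\eta(2i\tau)^2},\label{eq:i2}
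\end{align}
where $\eta(z)=e^{i\pi z/12}\prod_{n\ge1}(1-e^{2\pi inz})$.
\end{theorem}

Equation~\eqref{eq:i2} is the formula of~\cite{DJS} after a modular transformation. As $\tau\to\infty$, the two limits are asymptotic to $\sqrt3\sin(\frac\pi8)\,\tilde q^{5/96}$ and $\sqrt6\,\tilde q^{5/8}$, where $\tilde q=e^{-2\pi\tau}$. This exhibits the one-arm and two-arm exponents of Ising spin clusters together with their amplitudes. As $\tau\to0$, the limits are $1-q^{1/6}+o(q^{1/6})$ and $1-2q^{1/6}+o(q^{1/6})$. The boundary exponent $\frac16$ is the one measured in~\cite{LSA}.

The next theorem is conditional. Its hypothesis $(\mathrm H_Q)$, stated in Section~\ref{sec:lattice-prelim}, is that critical random-cluster loops in Jordan domains converge to CLE. This is known for $Q=2$~\cite{KS}. Convergence of chordal interfaces and of the whole-plane loop ensemble has been announced for all $Q\in[1,4]$ in~\cite{OAI}; we do not use that work.

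\begin{theorem}\label{thm:potts}
Assume $(\mathrm H_3)$. For the critical three-state Potts model,
\begin{align*}
\lim_{\delta\to0}p_R^\delta&=\frac{\sum_{k\in\Z}(-1)^k\big(q^{(12k+1)^2/120}-q^{(12k+3)^2/120}\big)}{\sum_{k\in\Z}2\sin\big(\frac{5\pi}6(2k+1)\big)\,q^{(10k-1)^2/120}},\\
\lim_{\delta\to0}p_{RB}^\delta&=\frac{\sum_{k\in\Z}\big(q^{(10k-1)^2/120}-q^{(10k+3)^2/120}\big)}{\sum_{k\in\Z}2\sin\big(\frac{5\pi}6(2k+1)\big)\,q^{(10k-1)^2/120}}.
\end{align*}
\end{theorem}

Both theorems come from an unconditional result in the continuum. It concerns the fuzzy Potts model, in which random-cluster (FK) clusters of weight $Q\in(0,4)$ are coloured red independently with probability $r\in(0,1)$. Define $u\in(\frac12,1)$ and $\alpha\in(1-u,u)$ by
\begin{equation}\label{eq:param}
\sqrt Q=-2\cos(\pi u),\qquad 2r-1=\tan(\pi u)\cot(\pi\alpha).
\end{equation}
The Potts model has $r=1/Q$, that is, $\alpha=2-2u$. Write $S_b=\sinh(\pi bx)$ and $C_b=\cosh(\pi bx)$. Suppose that $G(x)=\sum_{b>0}c_be^{-\pi bx}$ is a countable sum which converges absolutely for large $x$. We then set $\Theta[G](\tau)=\sum_bc_b\,q^{b^2/4u}$. Let
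\begin{align}
Z(\tau)&=\sum_{k\in\Z}\frac{\sin((2k+1)\pi u)}{\sin(\pi u)}\,q^{((2k+1)u-1)^2/4u},\label{eq:Z}\\
Z_{RB}(\tau)&=\sum_{k\in\Z}\Big(q^{((2k+1)u-1)^2/4u}-q^{((2k+1)u+2\alpha-1)^2/4u}\Big),\label{eq:ZRB}\\
Z_R(\tau)&=\Theta[G_R](\tau),\qquad G_R=\frac{4S_1C_uS_\alpha}{S_{\alpha+2u}+(1-rQ)S_\alpha}-2S_{1-u}.\label{eq:ZR}
\end{align}
Up to a factor independent of the model, $Z$ is the Potts partition function with free boundaries predicted in~\cite{SB}.

In Section~\ref{sec:cle} we define three measures on loops in the unit disk $\D$. The measure $\s n$ is the intensity of the outer loops of continuum FK clusters that surround $0$. The measures $\s n_R$ and $\s n_{RB}$ are this intensity weighted by the probability of the corresponding crossing between the loop and $\partial\D$. For a loop $\ell$ that avoids $\partial\D$, let $\Mod(\ell)$ be the modulus of the annulus between $\partial\D$ and the outer boundary of $\ell$.

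\begin{theorem}\label{thm:cont}
Let $Q\in(0,4)$ and $r\in(0,1)$. The functions $Z,Z_R,Z_{RB}$ are continuous and $Z>0$. On the set of loops that avoid $\partial\D$,
\[
\frac{d\s n_{\s a}}{d\s n}(\ell)=p_{\s a}(\Mod(\ell)),\qquad\text{where }p_{\s a}=\frac{Z_{\s a}}{Z}\text{ and }\s a\in\{R,RB\}.
\]
If $r=1/Q$, then
\begin{equation}\label{eq:ZRpotts}
Z_R(\tau)=\sum_{k\in\Z}(-1)^k\Big(q^{(2k+1-u)^2/4u}-q^{(2k+3-3u)^2/4u}\Big).
\end{equation}
\end{theorem}

\subsection{Proof strategy based on annuli cut out by the model}

The central idea is that of~\cite{SXZ}, which builds on~\cite{ARS}. Restricting an LQG annulus to a crossing event multiplies the law of its modulus by the crossing probability. The law of the modulus is determined by the two boundary lengths, and these are determined by a conformal radius in the disk. In~\cite{SXZ} the idea is implemented through the locality of percolation: the model in an annulus is a restriction of the model in a disk, and the underlying surface is the Brownian annulus. Neither fact is available here.

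We let the model create its own hole. Outside an FK cluster the spins have free boundary conditions, so each cluster around the origin produces an annulus of the right type. In the continuum, the loop measures involved are sums of compositions of boundary conformal loop ensembles (BCLE). Each BCLE step adds a layer to the LQG surface, and each layer is symmetric in its two boundaries. Reversing the order of the layers gives a Markov property at the inner boundary, and this identifies the surface as a Liouville field with a random modulus. We do not need to know beforehand that the crossing probability depends only on the modulus; this comes out of the argument.

It remains to replace the random hole by a given one. Spin crossing probabilities with free boundaries have no evident monotonicity in the domain. However, the influence of the hole is controlled by the ratio between the wired and the free probability that it is closed, and this ratio is monotone. On random holes the ratio is a density between two loop measures. The LQG argument shows that this density is a continuous function of the modulus, and a sandwich argument concludes.

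\subsection{Outlook and perspectives}

\begin{itemize}
\item Our lattice argument uses that the colouring comes from a Potts model with $Q\in\{2,3\}$. For other values of $(Q,r)$ we prove only the continuum statement.
\item For $Q=3$, it would be interesting to compute the probability that two prescribed spin values both cross. This event is not a function of a red--blue colouring, so Theorem~\ref{thm:cont} does not cover it.
\end{itemize}

\medskip\noindent\textbf{Organization of the paper.} Section~\ref{sec:prelim} introduces the lattice and continuum models, and Section~\ref{sec:lqg} the LQG tools. Section~\ref{sec:weld} contains the conformal welding results. Theorem~\ref{thm:cont} is proved in Section~\ref{sec:cont}, and Theorems~\ref{thm:ising} and~\ref{thm:potts} in Section~\ref{sec:lattice}. The series identities used along the way are proved in Section~\ref{sec:series}.

\section{The Potts model and coloured CLE}\label{sec:prelim}

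Throughout, $\kappa=\gamma^2=4u$ and $\kappa'=4/u$.

\subsection{The random-cluster representation}\label{sec:lattice-prelim}

Let $\phi^0_G$ and $\phi^1_G$ be the critical FK measures on a graph $G$ with free and wired boundary conditions. They give weight $\sqrt Q$ to each open edge and $Q$ to each cluster. In the Edwards--Sokal coupling, the Potts model is obtained from $\phi^0_G$ by giving the clusters independent uniform spins. We use the FKG inequality, the comparison of boundary conditions and Holley's criterion as in~\cite{Gri}, and the following crossing estimate.

\begin{proposition}[{\cite[Theorem 1.2]{DMT}}]\label{prop:rsw}
Let $1\le Q<4$ and $M>0$. There is $c>0$ with the following property. If two opposite sides of a discrete quad are at extremal distance at most $M$, then under any boundary conditions they are joined by an open path with probability at least $c$. The same holds for a dual-open path.
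\end{proposition}

Hypothesis $(\mathrm H_Q)$ says that for all $\Omega$ and $\Omega_\delta$ as above, the loops separating primal and dual clusters under $\phi^0_{\Omega_\delta}$ converge in law to a nested $\CLE_{\kappa'}$ in $\Omega$. The topology is that of~\cite{KL}: macroscopic loops are matched one-to-one and compared in the uniform distance. By duality the same then holds for wired boundary conditions.

Outermost loops have level $1$. The outer loops of primal clusters have odd level under $\phi^0$. Under $\phi^1$, those of the primal clusters not attached to the boundary have even level.

\subsection{CLE percolation and its encoding of the crossing events}\label{sec:cle}

A BCLE~\cite{MSW} is a conformally invariant family of boundary-touching loops. Almost surely a given point is surrounded by exactly one of its true loops or false loops. Put $\rho(\alpha)=2u-2\alpha-2$ and $\rho'(\alpha)=2(\alpha-u)/u$. The false loops of $\BCLE_\kappa(\rho(\alpha))$ are the true loops of a $\BCLE_\kappa(\rho(1-\alpha))$. A \emph{round} in a simply connected domain has three steps.
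\begin{enumerate}
\item Sample a $\BCLE_\kappa(\rho(\alpha))$. Call its true loops red and its false loops blue.
\item Sample a $\BCLE_{\kappa'}(\rho'(\alpha))$ inside each red loop and a $\BCLE_{\kappa'}(\rho'(1-\alpha))$ inside each blue loop. Their true loops inherit the colour and are added to a collection $\Gamma$.
\item In each domain enclosed by a true loop of Step 2, sample a non-nested $\CLE_{\kappa'}$. Add its loops to $\Gamma$ without a colour.
\end{enumerate}
Start in $\D$, and begin an independent new round in each domain enclosed by a false loop of Step 2 or by a loop of Step 3.

\begin{proposition}[{\cite[Section 7]{MSW}, \cite{MSW21}}]\label{prop:msw}
The collection $\Gamma$ is a nested $\CLE_{\kappa'}$, and its coloured loops are those of odd level. Given $\Gamma$, they are red independently with probability $r$. The loops of Step 1 are determined by the coloured ensemble. Every loop of $\Gamma$ that touches $\partial\D$ is produced in Step 2 of the first round.
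\end{proposition}

Among the Step 1 loops of all rounds that surround $0$, let $\Sigma_R$ be the first red one and $\Sigma_B$ the first blue one. Let $T_R$ be the event that $\Sigma_R$ precedes $\Sigma_B$, and let $T_B$ be its complement. On the lattice, a $*$-path may use diagonal steps.

\begin{proposition}[{\cite[Section 4]{KL}}]\label{prop:kl}
Assume $(\mathrm H_Q)$ with $1\le Q<4$. Jointly with the coloured FK loops of $\phi^0_{\Omega_\delta}$, the outer boundaries of the outermost red and blue clusters surrounding $0$ converge in law to $\Sigma_R$ and $\Sigma_B$. This holds both for nearest-neighbour clusters and for $*$-clusters.
\end{proposition}

Let $\s n$ and $\s n_{\rm ev}$ be the intensity measures of the loops of $\Gamma$ that surround $0$ and have odd and even level respectively. For a condition $E$, let $\s n[E]$ be the intensity of the odd loops around $0$ that satisfy $E$. Define
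\begin{equation}\label{eq:defn}
\begin{gathered}
\s n_R=\tfrac1r\,\s n[\text{the loop is red and is not inside }\Sigma_B],\\
\s n_{\rm circ}=\tfrac1{1-r}\,\s n[T_R,\text{ the loop is blue}]+\tfrac1r\,\s n[T_B,\text{ the loop is red}],\qquad \s n_{RB}=\s n-\s n_{\rm circ}.
\end{gathered}
\end{equation}
The meaning is as follows. A red FK cluster is reached by a red crossing exactly when no blue circuit surrounds it. Both colours cross exactly when the annulus contains no monochromatic circuit. Lemma~\ref{lem:average} makes this precise. Through conformal maps fixing $0$, all these measures are defined in any Jordan domain.

For a loop $\ell$ around $0$, let $D_\ell$ be the component of its complement containing $0$, and let $\mathrm{CR}(\ell)$ be the conformal radius of $D_\ell$ at $0$. For a rotation-invariant measure $\s m$ on such loops and $x\in\mathbb R$, put
\[
\h m(x)=\int\mathrm{CR}(\ell)^{\lambda(x)}\,\s m(d\ell),\qquad\lambda(x)=\frac{(1-u)^2}{2u}+\frac{ux^2}2.
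\]
Let $\s m^\circ$ be the restriction of $\s m$ to loops that avoid $\partial\D$. Let $\s m_1*\s m_2$ be the measure obtained by sampling $\ell$ from $\s m_1$ and then a second loop from $\s m_2$, transported conformally to $D_\ell$. Its transform is $\h m_1\h m_2$.

Let $\s a_R$ be the law of the loop around $0$ in $\BCLE_\kappa(\rho(\alpha))$, restricted to the event that it is a true loop. Let $\s b_R$ and $\s f_R$ be the law of the loop around $0$ in $\BCLE_{\kappa'}(\rho'(\alpha))$, restricted to true and to false loops respectively. Define $\s a_B,\s b_B,\s f_B$ by replacing $(\alpha,r)$ with $(1-\alpha,1-r)$. Let $\s c$ be the law of the outermost $\CLE_{\kappa'}$ loop around $0$.

\begin{proposition}\label{prop:cr}
With $k_\alpha=\dfrac{\sin(\pi(1-u)/u)\sin(\pi\alpha)}{\sin(\pi u)\sin(\pi(1-\alpha)/u)}$, we have
\[
\h a_R=\frac{S_\alpha}{k_\alpha S_u},\qquad\h b_R=k_\alpha r\sqrt Q\,\frac{S_{1-\alpha}}{S_1},\qquad\h f_R=k_\alpha\frac{S_{\alpha+u-1}}{S_1},\qquad\h c=\frac{\sqrt Q}{2C_u}.
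\]
The restriction of $\s c$ to loops that touch $\partial\D$ has transform $\sqrt Q\,S_{1-u}/S_1$.
\end{proposition}

\begin{proof}
The first three formulae are the BCLE conformal radius formulae of~\cite{LSYZ} in our parameters. Here we use that $r\sqrt Q=\sin(\pi(\alpha+u-1))/\sin(\pi\alpha)$ by~\eqref{eq:param}. The fourth is from~\cite{SSW}, and the last is~\cite[Theorem 1.2]{ASYZ}. For these two, see also~\cite[Proposition 2.8]{SXZ}.
\end{proof}

\section{Liouville quantum gravity surfaces}\label{sec:lqg}

We follow the conventions of~\cite[Sections 3 and 4]{SXZ}. Let $Q_\gamma=\frac\gamma2+\frac2\gamma$. A quantum surface is a domain with a field, modulo the coordinate change $\psi=\varphi\circ g+Q_\gamma\log|g'|$.

Let $\mathbb A_\tau=[0,\tau]\times(\mathbb R/\Z)$. The Liouville field $\LF_\tau$ is the law of a free boundary Gaussian free field (GFF) on $\mathbb A_\tau$ plus a constant sampled from Lebesgue measure. The field $\LF^\beta_\D$ is the law of $h-\beta\log|\cdot|+c$. Here $h$ is a free boundary GFF on $\D$ with boundary average zero, and $c$ is sampled from $e^{(\beta-Q_\gamma)c}dc$. Up to a constant, $\LF^\gamma_\D$ describes the quantum disk $\QD$ with one interior marked point. We write $\mathscr L_1$ and $\mathscr L_2$ for the outer and inner quantum boundary lengths of an annular surface, which may have pinch points.

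\begin{proposition}[{\cite[Theorem 1.6]{ARS}}]\label{prop:kpz}
For a finite measure $\mu$ on $(0,\infty)$ and $x\in\mathbb R$,
\[
\int e^{-\pi ux^2\tau}\mu(d\tau)=\frac{2S_u}{\pi\gamma x\,\Gamma(1+ix)}\int\LF_\tau\big[\mathscr L_1e^{-\mathscr L_1}\mathscr L_2^{ix}\big]\,\mu(d\tau).
\]
\end{proposition}

Uniform conformal welding is written $\Wd(\cA,\cA')=\int_0^\infty\Wd(\cA(l),\cA'(l))\,l\,dl$. The inner boundary of the first surface is glued to the outer boundary of the second, both of length $l$, with a uniform relative rotation. We say that a rotation-invariant measure $\s m$ on simple loops \emph{cuts out} $\cA$ if
\begin{equation}\label{eq:cut}
\QD\otimes\s m=\Wd(\cA,\QD).
\end{equation}
Then $\cA$ determines $\s m$. Moreover $\s m^\circ$ cuts out $\cA^\circ$, the restriction of $\cA$ to surfaces without pinch points.

\begin{lemma}\label{lem:length}
If a finite measure $\s m$ cuts out $\cA$, then $\cA[\mathscr L_1e^{-\mathscr L_1}\mathscr L_2^{ix}]=\Gamma(1+ix)\,\h m(x)$.
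\end{lemma}

\begin{proof}
This is the argument of~\cite[Lemma 5.3]{SXZ}. Let $z$ be real with $|z|<(1-u)/u$, and let $\beta=Q_\gamma+\gamma z/2$. Changing the weight of the interior insertion in~\eqref{eq:cut} gives
\[
\LF_\D^\beta\otimes\big(\mathrm{CR}^{\lambda(iz)}\s m\big)=\Wd(\cA,\LF^\beta_\D).
\]
The boundary length under $\LF_\D^\beta$ has density proportional to $l^{z-1}$. Hence $\cA[\mathscr L_1e^{-\mathscr L_1}\mathscr L_2^{z}]=\Gamma(1+z)\int\mathrm{CR}^{\lambda(iz)}d\s m$. Both sides are finite, since $\lambda(iz)>0$. They therefore extend analytically to the strip $|\mathrm{Re}\,z|<(1-u)/u$, and we take $z=ix$.
\end{proof}

\section{Conformal welding results}\label{sec:weld}

\subsection{Existing results}

For $0<W<\gamma^2/2$, the pinched annulus $\widetilde{\mathrm{QA}}(W)$ is a cyclic Poissonian chain of two-pointed quantum disks of weight $\gamma^2-W$; see~\cite[Definition 4.6]{SXZ}. The \emph{flip} of an annular surface is the same surface with the roles of its two boundaries exchanged.

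\begin{proposition}\label{prop:known}
There are finite measures $\s o_W$ that cut out $\widetilde{\mathrm{QA}}(W)$, and a probability measure $\s g$ on loops around $0$ with outer boundary $\partial\D$, such that the following hold.
\begin{enumerate}
\item[(i)] Up to positive constants, $\s a_R=\s o_{2u-2\alpha}$, $\s b_R=\s o_{2u+2\alpha-2}*\s g$ and $\s f_R=\s o_{2-2\alpha}*\s g$.
\item[(ii)] The law $\s t$ of $\partial D_\ell$ under $\s g$ cuts out a measure $\mathcal T$.
\item[(iii)] Both $\widetilde{\mathrm{QA}}(W)$ and $\mathcal T$ are invariant under the flip.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the welding theorems for BCLE in~\cite{LSYZ}. The first says that the true loop of $\BCLE_\kappa(\rho)$ around $0$ cuts out a multiple of $\widetilde{\mathrm{QA}}(\rho+2)$. The second says that the true loop of $\BCLE_{\kappa'}(\rho')$ splits a forested quantum disk into a forested $\widetilde{\mathrm{QA}}(\gamma^2-2+u\rho')$ and a forested quantum disk. For false loops, replace $\rho'$ by $\kappa'-6-\rho'$. The case $\rho'=0$ is~\cite[Lemma 4.22]{SXZ}.

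Let $\s g$ be the law of an $\mathrm{SLE}_{\kappa'}$ loop given its outer boundary. By~\cite[Lemma 4.19]{SXZ}, welding a forested circle to a forested quantum disk gives a multiple of $\QD\otimes\s g$. This yields (i). It also yields (ii), with $\mathcal T$ a multiple of the welding of two forested circles. Equivalently, $\mathcal T$ is the surface between the two boundaries of an $\mathrm{SLE}_{\kappa'}$ loop on a two-pointed quantum sphere, so it is flip invariant by the inversion symmetry of that loop~\cite{ACSW}. Finally, $\widetilde{\mathrm{QA}}(W)$ is flip invariant because each disk of the chain is symmetric in its two marked points.
\end{proof}

By (i), $\s b_R$ is proportional to $\s a_B*\s g$. Proposition~\ref{prop:cr} therefore shows that
\begin{equation}\label{eq:g}
\h g\ \text{ is a positive multiple of }\ S_u/S_1.
\end{equation}

\subsection{Compositions cut out Liouville fields}

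A \emph{word} is a finite $*$-product of the measures $\s o_W$ and $\s t$. The use of two Markov properties in the next proof is taken from the treatment of the Brownian annulus and of simple CLE in~\cite{ARS}.

\begin{lemma}\label{lem:word}
For every word $\s m$ there is a finite measure $\mu$ such that $\s m^\circ$ cuts out $\int\LF_\tau\,\mu(d\tau)$.
\end{lemma}

\begin{proof}
Let $\s m=\s m_1*\dots*\s m_j$, where $\s m_i$ cuts out $\cA_i$. Applying~\eqref{eq:cut} $j$ times shows that $\s m$ cuts out $\cA=\Wd(\cA_1,\dots,\cA_j)$. The interfaces are $\mathrm{SLE}_\kappa$-type curves, which are locally conformally removable. Removing them one at a time shows that the welded surface is a function of the glued pieces. By Proposition~\ref{prop:known}(iii), the flip of $\cA$ is thus $\Wd(\cA_j,\dots,\cA_1)$, which is cut out by the reversed word.

Embed a sample from $\cA^\circ$ as $(\mathbb A_\tau,\psi)$, with a uniform rotation and with the outer boundary at $\mathrm{Re}\,w=0$. Let $\Lambda_1$ be the kernel that keeps $\psi$ on $\{\mathrm{Re}\,w\ge2\tau/3\}$ and resamples the rest. The new field there is the harmonic extension of $\psi$ with zero normal derivative at $\mathrm{Re}\,w=0$, plus an independent GFF which is free at $\mathrm{Re}\,w=0$ and zero at $\mathrm{Re}\,w=2\tau/3$. Let $\Lambda_2$ be the mirror image of $\Lambda_1$. Both kernels preserve $\LF_\tau$.

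We claim that $\Lambda_1$ preserves $\cA^\circ$. Write $\LF_\D^\gamma$ in the coordinate $z=e^{-2\pi w}$ on the half-infinite cylinder. By Girsanov's theorem, its restriction to $\mathbb A_L$ is $\LF_L$ weighted by a function of the field on $\{\mathrm{Re}\,w=L\}$. So it has the above Markov property in any collar of the outer boundary.

Now fix the independent loop, and let $g$ map $\mathbb A_\tau$ conformally onto the region between the boundary and the loop. By Schwarz reflection, $\log|g'|$ is harmonic with zero normal derivative at $\mathrm{Re}\,w=0$. Hence $\Lambda_1$ preserves the law of $(\tau,\psi)$ under $\QD\otimes\s m^\circ$. By~\eqref{eq:cut}, this law is $\cA^\circ$ weighted by a positive function of $\mathscr L_2$. Since $\Lambda_1$ does not change $\mathscr L_2$, the claim follows. Applying the claim to the reversed word shows that $\Lambda_2$ also preserves $\cA^\circ$.

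Let $\xi_1$ and $\xi_2$ be the restrictions of $\psi$ to the circles at $\tau/3$ and $2\tau/3$, and let $\lambda^\tau_1,\lambda_2^\tau$ be their laws under $\LF_\tau$. The two circle averages have a positive joint density. The other Fourier modes form independent Gaussian pairs whose correlations decay exponentially in the frequency. By Kakutani's theorem, $(\xi_1,\xi_2)$ has a positive density $k_\tau$ with respect to $\lambda_1^\tau\otimes\lambda_2^\tau$.

Let $\nu_i$ be the law of $(\tau,\xi_i)$ under $\cA^\circ$. The two invariances give two expressions for the law of $(\tau,\xi_1,\xi_2)$:
\[
k_\tau\,\lambda_1^\tau(d\xi_1)\,\nu_2(d\tau,d\xi_2)=k_\tau\,\lambda_2^\tau(d\xi_2)\,\nu_1(d\tau,d\xi_1).
\]
Divide by $k_\tau$, and integrate $\xi_2$ against a function with $\lambda_2^\tau$-integral one. This gives $\nu_1=\mu(d\tau)\lambda_1^\tau$ for some measure $\mu$. Applying $\Lambda_2$ and then $\Lambda_1$ recovers the whole field from $\xi_1$, so $\cA^\circ=\int\LF_\tau\,\mu(d\tau)$. By Proposition~\ref{prop:kpz}, $\LF_\tau[\mathscr L_1e^{-\mathscr L_1}]$ does not depend on $\tau$. So $\mu$ is finite by Lemma~\ref{lem:length} with $x=0$.
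\end{proof}

\begin{proposition}\label{prop:key}
Let $\s k=\s m*\s g$, where $\s m$ is a countable positive combination of words, and assume that $\h k(0)<\infty$. There is a finite measure $\mu_{\s k}$ on $(0,\infty)$ such that
\begin{equation}\label{eq:key}
\int e^{-\pi ux^2\tau}\mu_{\s k}(d\tau)=c_u\,\frac{S_1}{x}\,\widehat{\s k^\circ}(x),
\end{equation}
where $c_u>0$ depends only on $u$. If $\s k'$ is another such measure and $\mu_{\s k}=f\mu_{\s k'}$, then $\s k^\circ=f(\Mod)\,\s k'^\circ$.
\end{proposition}

\begin{proof}
The loop from $\s m$ is the outer boundary of the loop from $\s k$, so $\s k^\circ=\s m^\circ*\s g$. Let $\mu_{\s k}$ be the corresponding combination of the measures in Lemma~\ref{lem:word}. Proposition~\ref{prop:kpz} and Lemma~\ref{lem:length} show that the left side of~\eqref{eq:key} is $\frac{2S_u}{\pi\gamma x}\widehat{\s m^\circ}$. Now use~\eqref{eq:g}. For the last statement, $\s m^\circ$ and $f(\Mod)\s m'^\circ$ cut out the same measure, so they are equal.
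\end{proof}

\section{Derivation of $p_R(\tau)$ and $p_{RB}(\tau)$}\label{sec:cont}

We use the following identities, which are proved in Section~\ref{sec:series}. Put
\[
G=\frac{4S_1C_u}{4C_u^2-Q}-2S_{1-u},\qquad G_{RB}=\frac{2S_\alpha S_{1-\alpha}}{S_u}-2S_{1-u},\qquad G_{\rm ev}=\frac{2\sqrt Q\,S_1}{4C_u^2-Q}.
\]

\begin{lemma}\label{lem:series}
For each $F\in\{G,G_R,G_{RB},G_{\rm ev}\}$, the function $\Theta[F]$ is well defined and analytic on $(0,\infty)$, and for large $x$,
\[
\int_0^\infty e^{-\pi ux^2\tau}\,\Theta[F](\tau)\,\frac{d\tau}{\sqrt\tau}=\frac{F(x)}{\sqrt u\,x}.
\]
Moreover $\Theta[G]=Z$ and $\Theta[G_{RB}]=Z_{RB}>0$. If $r=1/Q$, then~\eqref{eq:ZRpotts} holds.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cont} given Lemma~\ref{lem:series}]
Let $\s s_R=\s a_R*(\s f_R+\s b_R*\s c)$, and define $\s s_B$ likewise. Thus $\s s_R$ describes the domain around $0$ in which the second round starts, on the event $T_R$. Decomposing according to the rounds, as in the computation of the one-arm exponent in~\cite{LSYZ}, we get
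\begin{gather*}
\s c=\sum_{j\ge0}(\s a_R*\s f_R+\s a_B*\s f_B)^{*j}*(\s a_R*\s b_R+\s a_B*\s b_B),\qquad\s n=\sum_{j\ge0}\s c^{*(2j+1)},\qquad\s n_{\rm ev}=\s c*\s n,\\
\s n_R=\frac1r\sum_{j\ge0}\s s_R^{*j}*\s a_R*\s b_R,\qquad\s n_{\rm circ}=(\s s_R+\s s_B)*\s n.
\end{gather*}
For the last identity, note that on $T_R$ a blue loop around $0$ can only appear after the first round. The later rounds form an independent copy of the ensemble, in which blue loops have intensity $(1-r)\s n$. The same applies with the colours exchanged.

Since $\s g*\s m=\s t*\s m$ for every $\s m$, Proposition~\ref{prop:known} shows that $\s n,\s n_{\rm ev},\s n_R,\s n_{\rm circ}$ have the form required in Proposition~\ref{prop:key}.

We now compute their transforms. By Proposition~\ref{prop:cr} and the identity $S_uS_1-S_\alpha S_{\alpha+u-1}=S_{1-\alpha}S_{\alpha+u}$,
\[
1-\h s_R=\frac{S_{1-\alpha}}{S_uS_1}\Big(S_{\alpha+u}-\frac{rQS_\alpha}{2C_u}\Big),\qquad\h s_B=\frac{S_{1-\alpha}}{S_uS_1}\Big(S_{u-\alpha}+\frac{(1-r)QS_\alpha}{2C_u}\Big).
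\]
Subtracting, and using $S_{\alpha+u}-S_{u-\alpha}=2S_\alpha C_u$, gives
\[
1-\h s_R-\h s_B=\frac{S_\alpha S_{1-\alpha}}{S_uS_1}\cdot\frac{4C_u^2-Q}{2C_u}.
\]
The geometric series converge because $\lambda(x)>0$. Using $2C_uS_{\alpha+u}=S_{\alpha+2u}+S_\alpha$, we obtain
\begin{gather*}
\h n=\frac{2\sqrt Q\,C_u}{4C_u^2-Q},\qquad\h n_{\rm ev}=\frac Q{4C_u^2-Q},\\
\h n_R=\frac{2\sqrt Q\,C_uS_\alpha}{S_{\alpha+2u}+(1-rQ)S_\alpha},\qquad\h n-\h n_{\rm circ}=\frac{\sqrt Q\,S_\alpha S_{1-\alpha}}{S_uS_1}.
\end{gather*}

Next we remove the loops that touch $\partial\D$. By Proposition~\ref{prop:msw}, such a loop comes from Step 2 of the first round. Hence neither $\s n_{\rm ev}$ nor $\s n_{\rm circ}$ charges these loops, and on them $\s n_R=\s n=\s c$. Subtracting the last transform of Proposition~\ref{prop:cr}, we find
\[
\frac{2S_1}{\sqrt Q}\,\widehat{\s k^\circ}=G,\quad G_{\rm ev},\quad G_R,\quad G-G_{RB}\qquad\text{for}\qquad\s k=\s n,\quad\s n_{\rm ev},\quad\s n_R,\quad\s n_{\rm circ}.
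\]
Put $Z_{\rm ev}=\Theta[G_{\rm ev}]$. By~\eqref{eq:key}, Lemma~\ref{lem:series} and uniqueness of Laplace transforms, the four measures $\mu_{\s k}$ have densities $Z$, $Z_{\rm ev}$, $Z_R$ and $Z-Z_{RB}$ with respect to one and the same multiple of $\tau^{-1/2}d\tau$. In particular $Z\ge Z_{RB}>0$. The last statement of Proposition~\ref{prop:key} completes the proof.
\end{proof}

The proof also gives the following identity, which we need in the next section:
\begin{equation}\label{eq:even}
\s n_{\rm ev}=\frac{Z_{\rm ev}}{Z}(\Mod)\,\s n^\circ.
\end{equation}
The function $Z_{\rm ev}$ is analytic and not identically zero, so its zeros are isolated.

\section{From random annuli to deterministic annuli}\label{sec:lattice}

In this section $Q\in\{2,3\}$ and $r=1/Q$, and we assume $(\mathrm H_Q)$. Fix a homeomorphism $\Phi$ of the plane with $\Phi(0)=0$ and $\Phi(\overline\D)=H$, and let $H_s=\Phi(e^s\overline\D)$. The modulus of $\Omega\setminus H_s$ is continuous and strictly decreasing in $s$ near $0$.

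A connected set $K\subset\delta\Z^2$ is \emph{$s$-admissible} if $H_{-s}\cap\delta\Z^2\subset K\subset H_s$. For each $s>0$, the set $K_\delta$ is $s$-admissible when $\delta$ is small. Let $P_K$ be the Edwards--Sokal measure on $\Omega_\delta\setminus K$. Let $p^\delta_{\s a}(K)$ be the crossing probabilities defined with $K$ in place of $K_\delta$.

\subsection{Averaging over the hole}

For $s<s'$ and a loop $\ell$, let $F_{s,s'}(\ell)$ be the distance from $\ell$ to the complement of $H_{s'}\setminus H_s$. Below, $\sum_\ell$ runs over the outer loops of those primal clusters that surround $0$, and $K(\ell)$ is the set of vertices enclosed by $\ell$. If $F_{s,s'}(\ell)>0$, then $K(\ell)$ is connected and $H_s\cap\delta\Z^2\subset K(\ell)\subset H_{s'}$.

By Proposition~\ref{prop:rsw}, the number of such loops has exponential tails, uniformly in $\delta$. By the same proposition, with probability bounded below there is an open circuit surrounded by a dual circuit in any given sub-annulus. Hence $\E\sum_\ell F_{s,s'}(\ell)$ converges to $\int F_{s,s'}\,d\s n$ under free boundary conditions and to $\int F_{s,s'}\,d\s n_{\rm ev}$ under wired ones, and these limits are positive.

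\begin{lemma}\label{lem:average}
Let $F=F_{-s,s}$ and $\s a\in\{R,RB\}$. Under $\phi^0_{\Omega_\delta}$,
\[
\lim_{\delta\to0}\E\sum_\ell F(\ell)\,p_{\s a}^\delta(K(\ell))=\int F\,d\s n_{\s a}.
\]
\end{lemma}

\begin{proof}
If $\ell$ is the outer loop of a cluster, all edges leaving $K(\ell)$ are closed. Given this event, the configuration outside has law $P_{K(\ell)}$ and is independent of the colour of the cluster. We use Proposition~\ref{prop:kl} in a coupling with almost sure convergence.

By planar duality, a red crossing to $K(\ell)$ exists if and only if no blue $*$-circuit surrounds $K(\ell)$. So for $\s a=R$ the expectation equals
\[
\frac1r\,\E\sum_\ell F(\ell)\,1\{\ell\text{ is red and no blue $*$-circuit surrounds it}\}.
\]
A red loop $\ell$ and the outermost blue $*$-cluster around $0$ are nested. If $\ell$ is the inner one, its limit lies in the closed interior of $\Sigma_B$. If it is the outer one, its limit avoids the open interior of $\Sigma_B$. These cannot both hold, since a $\CLE_{\kappa'}$ loop is not contained in a simple loop. So the indicators converge, and the limit is $\int F\,d\s n_R$.

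Let $T_R^\delta$ be the event that some red $*$-circuit around $0$ is joined to $\partial\Omega_\delta$ by a red $*$-path, and define $T_B^\delta$ likewise. On $T_R^\delta$, every blue nearest-neighbour circuit around $0$ lies inside this red circuit. So $\limsup T_R^\delta\subset T_R$ almost surely, and similarly $\limsup T_B^\delta\subset T_B$. Also, $T_R^\delta\cup T_B^\delta$ occurs as soon as there is a monochromatic $*$-circuit around $0$. Hence $1_{T_R^\delta}\to1_{T_R}$ and $1_{T_B^\delta}\to1_{T_B}$ in probability.

Let $E_R(\ell)$ and $E_B(\ell)$ be the same events for the configuration outside $K(\ell)$, with circuits surrounding $K(\ell)$. Their union is the event that not both colours cross. Their intersection is contained in $T_R^\delta\cap T_B^\delta$, whose probability tends to $0$. If $\ell$ is blue, then $E_R(\ell)$ coincides with $T_R^\delta$. If $\ell$ is red, then $E_B(\ell)$ coincides with $T_B^\delta$. Comparing with~\eqref{eq:defn}, we see that $\E\sum_\ell F(\ell)(1-p^\delta_{RB}(K(\ell)))$ converges to $\int F\,d\s n_{\rm circ}$.
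\end{proof}

\subsection{Stability away from the hole}

\begin{lemma}\label{lem:tv}
Fix $\varepsilon>0$ with $H_\varepsilon\subset\Omega$. For $s$-admissible sets $K$ and $K'$, consider the total variation distance between the laws of the spins outside $H_\varepsilon$ under $P_K$ and $P_{K'}$. Its supremum over $K,K'$ tends to $0$ as $\delta\to0$ and then $s\to0$.
\end{lemma}

\begin{proof}
Choose $\varepsilon'\in(0,\varepsilon)$ such that the interior $U$ of $H_{\varepsilon'}$ satisfies $Z_{\rm ev}(\Mod(U\setminus H))>0$. Let $U_\delta$ approximate $U$. For any vertex set $K$ in the interior of $U_\delta$, let $\cl(K)$ be the event that all edges incident to $K$ are closed, and put
\[
M(K)=\frac{\phi^1_{U_\delta}[\cl(K)]}{\phi^0_{U_\delta}[\cl(K)]}.
\]
For $K_0\subset K$, the comparison of boundary conditions gives
\begin{equation}\label{eq:mono}
\frac{M(K)}{M(K_0)}=\frac{\phi^1_{U_\delta}[\cl(K)\mid\cl(K_0)]}{\phi^0_{U_\delta}[\cl(K)\mid\cl(K_0)]}\le1.
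\end{equation}

Let $\sigma$ be a spin configuration on the boundary of $U_\delta$ and outside $U_\delta$. By Bayes' formula,
\[
P_K[\sigma]=P_{K_0}[\sigma]\,\frac{P_{K_0}[\cl(K)\mid\sigma]}{P_{K_0}[\cl(K)]}.
\]
Given $\sigma$, the edges inside $U_\delta$ follow an FK measure conditioned on the decreasing event that boundary vertices with different spins are not connected, and this FK measure can be taken wired. By FKG, the numerator above is at least the numerator in~\eqref{eq:mono}. By the comparison of boundary conditions, the denominator is at most the denominator in~\eqref{eq:mono}. So the two laws of $\sigma$ are within total variation distance $1-M(K)/M(K_0)$.

Write $M_s=M(H_s\cap\delta\Z^2)$, and take $K_0=H_{-s}\cap\delta\Z^2$. By monotonicity of $M$, it remains to show that $M_s/M_{-s}\to1$ as $\delta\to0$ and then $s\to0$.

Given that the edges leaving $K(\ell)$ are closed, the configuration on $K(\ell)$ is free under both $\phi^1_{U_\delta}$ and $\phi^0_{U_\delta}$. Hence $M(K(\ell))$ is the ratio of the wired and free probabilities that $\ell$ is the outer loop of a cluster. For $s_1<s_2$, monotonicity now gives
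\[
M_{s_2}\le\frac{\phi^1_{U_\delta}\big[\sum_\ell F_{s_1,s_2}(\ell)\big]}{\phi^0_{U_\delta}\big[\sum_\ell F_{s_1,s_2}(\ell)\big]}\le M_{s_1}.
\]
By~\eqref{eq:even}, applied in $U$, the middle term converges to an average of $Z_{\rm ev}/Z$ over moduli between $\Mod(U\setminus H_{s_2})$ and $\Mod(U\setminus H_{s_1})$. Take $(s_1,s_2)=(s,2s)$ to bound $M_s$ from below, and $(s_1,s_2)=(-2s,-s)$ to bound $M_{-s}$ from above. As $s\to0$, both bounds tend to the same positive number $(Z_{\rm ev}/Z)(\Mod(U\setminus H))$.
\end{proof}

\subsection{Stability near the hole}

The next lemma adapts Kesten's extremal crossing argument for percolation. We leave implicit the approximation of arcs and quads by lattice ones.

\begin{lemma}\label{lem:near}
For an $\varepsilon$-admissible $K$, consider the $P_K$-probability that a red path joins $\partial\Omega_\delta$ to a neighbour of $H_\varepsilon\cap\delta\Z^2$, but no red crossing to $K$ exists. Its supremum over $K$ tends to $0$ as $\delta\to0$ and then $\varepsilon\to0$. The same holds for blue.
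\end{lemma}

\begin{proof}
\emph{Step 1: a connection estimate.} Suppose that the colours of a set of vertices have been revealed. Consider a quad with one side on a revealed monochromatic path $\zeta$ and the opposite side along $K$, which contains no other revealed vertex. Suppose that its two remaining sides are at extremal distance at least $m$. We claim that, given the revealed colours and all edges outside the quad, an open path in the quad joins $\zeta$ to a neighbour of $K$ with probability at least $c(m)>0$. Such a path has the colour of $\zeta$.

Given the revealed colours, a cluster has weight $Q$ if it contains no revealed vertex. It has weight $1$ or $Q-1$ if its revealed vertices are all red or all blue, and weight $0$ otherwise. Given all other edges, the odds that an edge is open are therefore:
\begin{itemize}
\item $\sqrt Q$ if its endpoints are already connected;
\item $1/\sqrt Q$ if they are not, and one of their clusters has no revealed vertex;
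\item in $[1/\sqrt Q,\sqrt Q]$ if both clusters contain revealed vertices of the same colour;
\item $0$ in the remaining case.
\end{itemize}
By Holley's criterion, the edges in the quad are dominated by the wired measure. Split the quad into three quads of comparable extremal length, each running from $\zeta$ to $K$. By Proposition~\ref{prop:rsw}, with probability bounded below both outer quads contain a dual path from $\zeta$ to $K$.

Condition on the outermost such dual paths and on the edges beyond them. A cluster in the region between them can leave that region only through $\zeta$. So the last case of the list does not occur there, and the edges dominate the free measure. Proposition~\ref{prop:rsw}, applied to the middle quad, proves the claim.

\emph{Step 2: extremal crossings.} Use the coordinates $(s,\theta)\mapsto\Phi(e^{s+i\theta})$, and fix $s_0>0$ with $H_{s_0}\subset\Omega$. Let $\mathcal R=(\varepsilon,s_0)\times(-\frac{3\pi}4,\frac{3\pi}4)$. Call $\{\varepsilon\}\times[-\frac\pi4,\frac\pi4]$ its bottom, the two other parts of $\{s=\varepsilon\}$ its left and right sides, and the rest of its boundary its top. A red path from $\partial\Omega_\delta$ to $H_\varepsilon$ contains a top-to-bottom crossing of $\mathcal R$ or of one of its three images under quarter turns in $\theta$. It suffices to treat $\mathcal R$.

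Let $\zeta_1$ be the leftmost red top-to-bottom crossing. Inductively, let $\zeta_j^*$ be the leftmost blue $*$-crossing to the right of $\zeta_j$, and let $\zeta_{j+1}$ be the leftmost red crossing to the right of $\zeta_j^*$. By planar duality, every red top-to-bottom crossing is in the red cluster of some $\zeta_j$. The path $\zeta_j$ is found by revealing only colours of vertices of $\mathcal R$ on it or to its left. Any two disjoint arcs from the right side of $\zeta_j$ to $K$ that avoid the revealed set bound, with $\zeta_j$ and $K$, a quad as in Step 1. Here we use that $K$ is connected.

Fix two disjoint three-sided arcs in the coordinates $(s,\theta)$, independent of $\varepsilon$. Each starts inside $H_{-s_0}$, enters $\mathcal R$ through its left side, passes over the bottom, leaves through the right side and ends inside $H_{-s_0}$. Follow each from its last visit to $\zeta_j$ until it reaches $K$. An open path from $\zeta_j$ to $K$ between these two arcs joins $\zeta_j$ to the right side of $\mathcal R$, and so prevents $\zeta_j^*$ from existing. By Step 1, $\zeta_j$ exists with probability at most $(1-c)^{j-1}$, with $c$ independent of $\varepsilon$.

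\emph{Step 3: many chances to reach $K$.} Let $z_j$ be the endpoint of $\zeta_j$ on the bottom. Extend $\zeta_j$ by the segment of constant $\theta$ from $z_j$ down to $s=-2\varepsilon$. This segment has Euclidean diameter at most some $\varrho(\varepsilon)$, which tends to $0$ with $\varepsilon$. Let $\mathcal R_j$ be the part of $(-2\varepsilon,s_0)\times(-\frac{3\pi}4,\frac{3\pi}4)$ to the right of the extended path. The boundary of $\mathcal R_j$ consists of $\zeta_j$, the segment, an arc of $\partial H_{-2\varepsilon}$, and a remaining part at distance at least some fixed $d>0$ from $z_j$.

Each circle around $z_j$ of radius $2^i\varrho(\varepsilon)<d$, with $i\ge1$, contains a crosscut of $\mathcal R_j$ that separates the segment from this remaining part. The crosscut runs from $\zeta_j$ to $\partial H_{-2\varepsilon}$, and we stop it when it reaches $K$. Order the resulting arcs along $\zeta_j$. Consecutive arcs bound disjoint quads. A curve joining two such arcs crosses a round annulus of ratio $2$, so Step 1 applies with a universal $m$.

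Hence, given $\zeta_j$, the probability that it is not joined to a neighbour of $K$ in red is at most $C(\varrho(\varepsilon)/d)^{c'}$. Multiplying by $(1-c)^{j-1}$ and summing over $j$ proves the lemma for red. The proof for blue is the same.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:ising} and~\ref{thm:potts}}

The last ingredient is a pair of product formulae, proved in Section~\ref{sec:series}.

\begin{lemma}\label{lem:product}
If $u=\frac34$ and $\alpha=\frac12$, then $Z$ is the denominator in~\eqref{eq:i1}, and $Z_{RB}/Z$ is the right side of~\eqref{eq:i2}.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:ising} and~\ref{thm:potts} given Lemma~\ref{lem:product}]
Let $\s a\in\{R,RB\}$. By Lemma~\ref{lem:near}, we may replace the target $K$ of the crossings by $H_\varepsilon$, with an error that is uniformly small for small $\varepsilon$. The modified events depend only on the spins outside $H_\varepsilon$. Lemma~\ref{lem:tv} then gives
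\begin{equation}\label{eq:equi}
\lim_{s\to0}\ \limsup_{\delta\to0}\ \sup_{K\ s\text{-admissible}}\big|p^\delta_{\s a}(K)-p^\delta_{\s a}(K_\delta)\big|=0.
\end{equation}
On the other hand, let $F=F_{-s,s}$. By Lemma~\ref{lem:average} and Theorem~\ref{thm:cont},
\[
\lim_{\delta\to0}\frac{\E\sum_\ell F(\ell)\,p_{\s a}^\delta(K(\ell))}{\E\sum_\ell F(\ell)}=\frac{\int F\,p_{\s a}(\Mod)\,d\s n}{\int F\,d\s n}.
\]
The ratio on the left is an average of $p^\delta_{\s a}(K)$ over $s$-admissible sets. The ratio on the right tends to $p_{\s a}(\tau)$ as $s\to0$, since $p_{\s a}$ is continuous. With~\eqref{eq:equi}, this shows that $p^\delta_{\s a}(K_\delta)\to p_{\s a}(\tau)$.

For $Q=2$, hypothesis $(\mathrm H_2)$ holds and $(u,\alpha)=(\frac34,\frac12)$. Theorem~\ref{thm:ising} follows from~\eqref{eq:ZRpotts} and Lemma~\ref{lem:product}. For $Q=3$ we have $(u,\alpha)=(\frac56,\frac13)$, and Theorem~\ref{thm:potts} follows from~\eqref{eq:Z}, \eqref{eq:ZRB} and~\eqref{eq:ZRpotts}.
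\end{proof}

\section{Series identities: proof of Lemmas~\ref{lem:series} and~\ref{lem:product}}\label{sec:series}

\begin{proof}[Proof of Lemma~\ref{lem:series}]
Write $e_b=e^{-\pi bx}$. For $b>0$,
\[
\int_0^\infty e^{-\pi ux^2\tau}q^{b^2/4u}\frac{d\tau}{\sqrt\tau}=\frac{e_b}{\sqrt u\,x}.
\]
Suppose that $F=\sum_{b>0}c_be_b$ converges absolutely for large $x$. Then the Laplace identity follows by Fubini's theorem. The series $\Theta[F]$ converges locally uniformly on $\{\mathrm{Re}\,\tau>0\}$, so it is analytic. It remains to find the expansions.

We have $4C_u^2-Q=2C_{2u}-2\cos(2\pi u)$, and therefore
\[
\frac1{4C_u^2-Q}=\sum_{k\ge1}\frac{\sin(2k\pi u)}{\sin(2\pi u)}\,e_{2ku},\qquad\frac{2C_u}{4C_u^2-Q}=\sum_{k\ge0}\frac{\sin((2k+1)\pi u)}{\sin(\pi u)}\,e_{(2k+1)u}.
\]
Multiply both series by $2S_1=e_{-1}-e_1$. Since $2u>1$, the first gives an expansion of $G_{\rm ev}$ with positive exponents. In the second, the only growing term is $e_{u-1}$, and subtracting $2S_{1-u}$ replaces it by $e_{1-u}$. So
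\[
G=\sum_{k\in\Z}\frac{\sin((2k+1)\pi u)}{\sin(\pi u)}\,e_{|(2k+1)u-1|},
\]
which gives $\Theta[G]=Z$.

Next, $2S_\alpha S_{1-\alpha}-2S_{1-u}S_u=C_{2u-1}-C_{2\alpha-1}$. For $|b|<u$ we have $C_b/S_u=\sum_{k\in\Z}e_{|(2k+1)u+b|}$. Hence
\[
\Theta[G_{RB}]=\vartheta(2u-1)-\vartheta(2\alpha-1),\qquad\vartheta(b)=\sum_{k\in\Z}q^{((2k+1)u+b)^2/4u},
\]
and this is~\eqref{eq:ZRB}. The function $\vartheta(b)$ is a multiple of the heat kernel on a circle of length $2u$, evaluated at distance $u-|b|$. It is thus strictly increasing in $|b|\in[0,u]$. Since $|2\alpha-1|<2u-1$, we get $Z_{RB}>0$.

Finally,
\[
G_R=e_{u-1}\,\frac{(1-e_2)(1+e_{2u})(1-e_{2\alpha})}{1-e_{2\alpha+4u}+(1-rQ)(e_{2u}-e_{2u+2\alpha})}-e_{u-1}+e_{1-u}.
\]
For large $x$ we expand the fraction as a geometric series. The terms $e_{u-1}$ cancel, and all other exponents are positive because $\alpha>1-u$.

If $r=1/Q$, then $\alpha+2u=2$, and
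\[
G_R=\frac{2C_uS_{2-2u}}{C_1}-2S_{1-u}=\frac{S_u-S_{3u-2}}{C_1}.
\]
For $|b|<1$ we have $S_b/C_1=\sum_{k\in\Z}(-1)^ke_{|2k+1-b|}$. Taking $b=u$ and $b=3u-2$ gives~\eqref{eq:ZRpotts}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
For $u=\frac34$, the coefficient in~\eqref{eq:Z} is $(-1)^{k(3k+1)/2}$ and the exponent is $\frac1{48}+\frac{k(3k-1)}4$. Euler's pentagonal number theorem, in the variable $-q^{1/2}$, gives
\[
Z=q^{1/48}\prod_{n\ge1}(1-q^n)(1+q^{n-1/2}).
\]
Put $y=q^{1/6}$. By~\eqref{eq:ZRB} and the Jacobi triple product,
\[
Z_{RB}=\sum_{m\ge1\text{ odd}}2\cos\Big(\frac{\pi m}3\Big)y^{m^2/8}=y^{1/8}\prod_{n\ge1}(1-y^n)\frac{1+y^{3n}}{1+y^n}.
\]
Therefore
\[
\frac{Z_{RB}}Z=\prod_{n\ge1}\frac{(1-y^n)(1+y^{6n})}{(1+y^n)(1-y^{6n})}=\frac{\eta(\frac i{12\tau})^2\,\eta(\frac i\tau)}{\eta(\frac i{6\tau})\,\eta(\frac i{2\tau})^2}.
\]
The relation $\eta(i/t)=\sqrt t\,\eta(it)$ turns this into~\eqref{eq:i2}.
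\end{proof}

\end{document}
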